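\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Frobenius and monodromy on proper rigid spaces:\\ the inverse problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\para}{\par\medskip\refstepcounter{thm}\noindent{\bf\thethm}\ }
\newcommand{\pf}{\noindent{\sc Proof:}\ }
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\WD}{\mathrm{WD}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Fil}{\mathrm{Fil}}

\begin{document}
\maketitle

\begin{abstract}
For every $i\ge2$ we determine which Frobenius-semisimple Weil--Deligne representations occur in the $i$-th cohomology of smooth proper rigid spaces over a $p$-adic field, in $\ell$-adic and in Hyodo--Kato cohomology. The only constraints are on the eigenvalues of Frobenius; there is none on the monodromy operator. We also show that, up to shift and Tate twist, the cohomology of every pair of quasi-projective varieties is a direct summand, as a Galois representation, of that of a smooth proper rigid space. Finally, a local system on a quotient of Drinfel'd's half plane yields a smooth proper space whose cohomology contains an irreducible crystalline representation with two different weights.
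\end{abstract}

\begin{center}{\bf Introduction}\end{center}

Let $K$ be a finite extension of $\Q_p$ with residue field $\mathbb F_q$, and let $X$ be a smooth proper rigid space over $K$. For every prime $\ell$, the geometric \'etale cohomology $H^i(X)$ with coefficients in $\Q_\ell$ defines a Weil--Deligne representation $\WD(H^i(X))$. For $\ell=p$ this is Hyodo--Kato cohomology. Its operators $\phi$ and $N$ were constructed by Grosse-Kl\"onne \cite{GK} for semistable dagger spaces, and were globalized and compared with \'etale cohomology by Colmez and Nizio\l\ \cite{CN1}, \cite{CN2}.

If $X$ is projective, the monodromy-weight conjecture predicts that $N^j$ maps the part of Frobenius weight $i+j$ isomorphically onto the part of weight $i-j$. Known cases include quotients of Drinfel'd's symmetric space \cite{It}, \cite{dS} and complete intersections in toric varieties \cite{Sc1}, \cite{BKV}. The Hopf surface, whose $H^1$ is a line of weight $0$, shows that the prediction fails for general $X$.

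In this paper we ask which Frobenius and monodromy operators do occur. Say that a Weil--Deligne representation has {\it level $\le i$} if every eigenvalue $\alpha$ of geometric Frobenius is a Weil $q$-number such that $\alpha$ and $q^i/\alpha$ are algebraic integers.

\begin{thm}\label{A} {\rm (Theorem \ref{main})} Let $i\ge2$ and let $V$ be a Frobenius-semisimple Weil--Deligne representation of $K$ over $\Qb$. The following are equivalent.\\
(a) $V$ has level $\le i$.\\
(b) There is a smooth, proper, geometrically connected $X$ over $K$ such that $V$ is a direct summand of $\WD(H^i(X))$ for every prime $\ell$, including $\ell=p$.\\
(c) For some smooth proper $X$ and some $\ell$, $V$ is a subquotient of $\WD(H^i(X))$.
\end{thm}

Condition (a) does not involve $N$, and it holds for the cohomology of all quasi-compact semistable spaces, proper or not. So properness imposes no further condition. For example, the unramified or crystalline character $\Q_\ell(-i)$, of the largest possible weight $2i$, is a direct summand of some $H^i(X)$. For $\ell\ne p$ the theorem classifies the Frobenius-semisimple Galois representations that occur in degree $i$.

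For $\ell=p$ the Galois representation also records the Hodge filtration. Our second result keeps this information. It says that smooth proper rigid spaces see all the mixed representations of algebraic geometry, with their extension classes.

\begin{thm}\label{B} {\rm (Theorem \ref{mixed})} Let $Z$ be a quasi-projective $K$-scheme and $Z'$ a closed subscheme. There are a smooth proper rigid space $X$ over $K$ and integers $a,b$ such that, for all $i$ and all primes $\ell$, the Galois representation $H^i(Z,Z')(-a)$ is a direct summand of $H^{i+b}(X)$.
\end{thm}

In both constructions the irreducible constituents come from projective varieties. For $\ell\neq p$, an irreducible representation has a single Frobenius weight. One might hope that, for $\ell=p$, at least the irreducible pieces of $H^i(X)$ are pure. This is false as well.

\begin{thm}\label{C} {\rm (Theorem \ref{impure})} For every $p$ there is a smooth proper rigid space $X$ over $\Q_p$ such that $H^3(X)\otimes\Qb_p$ contains an irreducible two dimensional crystalline representation with Frobenius eigenvalues of the form $\lambda$, $p\lambda$.
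\end{thm}

The implication (c)$\Rightarrow$(a) in Theorem \ref{A} is standard; for $\ell\ne p$ compare Mieda \cite{Mi}. The new part is the converse, in the prescribed degree and without any twist. The closest earlier work known to us consists of individual examples of non-K\"ahler behaviour, such as the Hopf surface and Petrov's counterexamples to Hodge symmetry \cite{Pe}, and of consequences of the monodromy-weight property when it holds \cite{PZ}.

Our spaces are not algebraic. We do not settle the monodromy-weight conjecture for projective varieties, nor the conjecture of Schneider discussed in \cite{GK}. We also do not classify the Hodge filtrations that occur.

Here are the ideas behind Theorems \ref{A} and \ref{B} in the simplest cases. Let $E=\Gm/\pi^{\Z}$ be a Tate curve and let $\tau\in H^1(E)$ be the class of its uniformization, which spans the image of $N$.

Case 1: Let $A$ be an abelian variety with good reduction. In $H^2(A\times E)$ the operator $N$ maps a copy of $H^1(A)(-1)$, of weight $3$, onto $H^1(A)\otimes\tau$. There is an analytic $A$-torsor over $A\times E$ on which exactly $H^1(A)\otimes\tau$ dies. Its $H^2$ has a summand of weight $3$ killed by $N$. This torsor is an analogue of the Iwasawa manifold.

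Case 2: Let $D=\{s=0\}$ be a smooth divisor on a smooth projective $Y$, with complement $j:U\to Y$. Divide the conic bundle $tu=s$ by $(t,u)\mapsto(\pi t,\pi^{-1}u)$. The fibres over $U$ become Tate curves, while those over $D$ have the cohomology of a circle. So the second direct image is $j_!\Q_\ell(-1)$. This quotient is only a stack, but it can be approximated by smooth proper spaces. The approximation is modelled on Totaro's for classifying spaces \cite{To}, and on the complex torus bundles of Calabi--Eckmann and Bosio--Meersseman \cite{BM}.

Section 1 collects the tools and section 2 proves the bound on the level. Sections 3 and 4 prove Theorem \ref{A}, and section 5 proves Theorem \ref{B}. In section 6 we construct an integral representation of a Schottky group that carries a harmonic function on the Bruhat--Tits tree. In section 7 we use it as a coefficient system on a quotient of Drinfel'd's half plane to prove Theorem \ref{C}.

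\medskip
{\it Notations:} We fix a uniformizer $\pi$ of $K$ and let $C$ be a completed algebraic closure. Rigid spaces are viewed as Berkovich spaces, and varieties are identified with their analytifications. The prime $\ell$ is arbitrary unless specified, and
$$H^i(X)=\Q\otimes\varprojlim_n H^i_{et}(X_C,\Z/\ell^n).$$
Relative cohomology is the cohomology of the extension by zero. The functor $\WD$ takes values in representations over $\Qb_\ell$; see \cite{De}, and \cite{Fo} for $\ell=p$. It is exact and commutes with tensor products and induction. Representations over $\Qb$ are viewed over $\Qb_\ell$ through an arbitrary embedding. A Weil $q$-number of weight $w\in\Z$ is an algebraic number all of whose complex absolute values are $q^{w/2}$. We write $\chi_\alpha$ for the unramified character sending geometric Frobenius to $\alpha$, and $\Sp(n)$ for the indecomposable representation with trivial inertia action and eigenvalues $1,q,\ldots,q^{n-1}$.

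\section{Tools}

\para\label{facts} We use the following facts on \'etale cohomology.

(i) For a constructible torsion sheaf on a variety over a complete algebraically closed extension of $K$, algebraic and analytic cohomology agree \cite{Be3}, \cite{Hu}.

(ii) If $g$ is proper, the stalks of $R^bg_*\Z/\ell^n$ are the cohomology groups of the geometric fibres of $g$ (\cite{Be1} 5.3.1).

(iii) Let $X$ be smooth and proper of pure dimension $d$. Then the groups $H^i_{et}(X_C,\Z/\ell^n)$ are finite, and the K\"unneth formula holds for $H^*(X)$. If $D$ is a strict normal crossings divisor on $X$, possibly empty, then $H^i(X-D)$ is finite dimensional and dual to $H^{2d-i}(X,D)(d)$. See \cite{Be1}, \cite{Hu} for $\ell\ne p$, and \cite{Sc2}, \cite{LLZ} for $\ell=p$.

(iv) For $\ell=p$ and $X$ smooth and proper, $H^i(X)$ is potentially semistable, and its $(\phi,N)$-module is the Hyodo--Kato cohomology of $X$ \cite{CN2}. The latter satisfies \'etale descent for dagger spaces, and on strictly semistable ones it is the cohomology of \cite{GK}; see \cite{CN1}.

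\para\label{tate} Let $E=\Gm/\pi^\Z$, and let $\tau\in H^1(E)$ be the class of the covering $\Gm\to E$. We have
$$H^1(E)/\Q_\ell\tau=\Q_\ell(-1),\qquad \WD(H^1(E))=\Sp(2).$$
If $W\to P$ is a $\Gm^e$-torsor, then $W/(\pi^\Z)^e\to P$ is a locally trivial $E^e$-torsor, hence smooth and proper. In particular the Hopf space
$$S_n=(\A^n-0)/\pi^\Z\qquad(n\ge2)$$
is smooth and proper. In degrees $<2n-1$ its cohomology is spanned by $1$ and by the class $\tau'\in H^1(S_n)$ of the defining covering. This follows from the Hochschild--Serre spectral sequence and \ref{facts}(i).

\begin{lem}\label{weil} Let $L/K$ be a finite Galois extension and let $X$ be smooth, proper and geometrically connected over $L$. There is a smooth, proper, geometrically connected $X'$ over $K$ such that $\Ind_L^KH^i(X)$ is a direct summand of $H^i(X')$ for all $i\ge1$ and all $\ell$.
\end{lem}

\pf The product of the conjugates $X^\sigma$, $\sigma\in\mathrm{Gal}(L/K)$, carries a descent datum. This datum is effective, since the quotient by an \'etale equivalence relation with closed diagonal exists (\cite{CT} Theorem 1.2.2). Let $X'$ be the quotient. In the K\"unneth decomposition of $H^i(X')$, the sum of the $H^i(X^\sigma)$ is the induced representation, and the sum of the other terms is Galois stable. \qed

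\section{The bound on the level}

\para Having level $\le i$ is stable under subquotients and extensions, and can be tested after a finite extension of $K$. If $V$ has level $\le a$ and $b\ge0$, then $V(-b)$ has level $\le a+b$.

Let $Y$ be a smooth variety over $\mathbb F_q$. Its $a$-th $\ell$-adic or rigid cohomology has level $\le a$. For projective $Y$ this follows from the Weil conjectures and \cite{KM}, because $q^a/\alpha=\overline\alpha$. In general, by \cite{dJ} and the trace map we may assume that $Y$ is the complement of a strict normal crossings divisor in a smooth projective variety. Then $H^a(Y)$ is built from subquotients of groups $H^{a-b}(-)(-b)$ of smooth projective varieties.

\begin{pro}\label{level} For $X$ smooth and proper over $K$, $\WD(H^i(X))$ has level $\le i$.
\end{pro}

\pf By \cite{Ha}, $X$ has an \'etale hypercovering by quasi-compact spaces that have strictly semistable models over finite extensions of $K$. The same holds for dagger spaces \cite{CN1}. By descent, using \ref{facts}(iv) if $\ell=p$, it suffices to bound the level of the $\ell$-adic or Hyodo--Kato cohomology of such a space. Let $Y^t$ be the disjoint union of the $t$-fold intersections of components of its special fibre.

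For $\ell\ne p$ we use nearby cycles \cite{Be2}. The sheaf $R^b\Psi\Q_\ell$ has a right resolution by the sheaves $\Q_{\ell,Y^t}(-b)$ with $t>b$ \cite{RZ}. Hence $H^i$ is built from subquotients of $H^a(Y^t)(-b)$ with $b\ge0$ and $a+b\le i$.

For $\ell=p$ the weight spectral sequence of \cite{GK}, section 5, gives the same conclusion. Its terms in total degree $i$ are the groups $H_{rig}^{i-2j-k}(Y^{2j+k+1})(-j-k)$ with $j\ge0$ and $j+k\ge0$. \qed

\section{Torsors over products of abelian varieties}

\para For an abelian variety $A$ over $K$ let
$$M(A)=(A\times A\times\Gm)/\gamma^\Z,\qquad\gamma(a,b,x)=(a,\,a+b,\,\pi x).$$
The map $(a,b,x)\mapsto(a,x)$ makes $M(A)$ a locally trivial $A$-torsor over $A\times E$. So $M(A)$ is smooth and proper. The map
$$\delta(a,b,x)=(2a,\,4b,\,x^2)$$
satisfies $\delta\gamma=\gamma^2\delta$. It therefore defines an endomorphism of $M(A)$. This endomorphism covers multiplication by $2$ on $A\times E$ and is compatible with multiplication by $4$ on the structure group.

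Let $g:X\to B$ be any locally trivial torsor under an abelian variety $F$, with $B$ smooth and proper. Translations act trivially on the cohomology of $F$. So by \ref{facts}(i),(ii) the sheaves $R^bg_*\Z/\ell^n$ are geometrically constant, and there is a multiplicative, Galois equivariant spectral sequence
\begin{gather}E_2^{ab}=H^a(B)\otimes H^b(F)\Longrightarrow H^{a+b}(X).\tag{$*$}\end{gather}

\begin{lem}\label{trans} For $M(A)\to A\times E$, the image of $d_2:H^1(A)\to H^2(A\times E)$ is $H^1(A)\otimes\tau$.
\end{lem}

\pf The image of $d_2$ is the kernel of $H^2(A\times E)\to H^2(M(A))$, and its dimension is at most that of $H^1(A)$. It is thus enough to show that $a^*y\cup\tau$ vanishes on $M(A)$ for every $y\in H^1(A)$.

Put $\widetilde M=A\times A\times\Gm$. The covering gives an exact sequence
$$H^1(\widetilde M)\stackrel{\gamma^*-1}{\longrightarrow}H^1(\widetilde M)\stackrel{\partial}{\longrightarrow}H^2(M(A)),$$
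in which $\partial(z|_{\widetilde M})=\pm z\cup\tau$ for $z\in H^1(M(A))$. Since $(\gamma^*-1)b^*y=a^*y$, the claim follows. \qed

\begin{pro}\label{torsor} Let $A_1,\ldots,A_n$ be abelian varieties over $K$ and let $c\ge0$, with $(n,c)\ne(0,1)$. There is a smooth, proper, geometrically connected $X$ over $K$ such that, for every $\ell$, the Galois representation
$$H^1(A_1)\otimes\cdots\otimes H^1(A_n)\,(-c)$$
is a direct summand of $H^{n+c}(X)$.
\end{pro}

\pf Let $i=n+c$ and $J=\{n+1,\ldots,i\}$. For $j\in J$ put $A_j=E$, write $\tau_j$ for its class $\tau$, and choose an index $\sigma(j)\ne j$ in $\{1,\ldots,i\}$. Let $B=A_1\times\cdots\times A_i$. Pull back $M(A_{\sigma(j)})$ along $B\to A_{\sigma(j)}\times A_j$, and let $X$ be the fibre product over $B$ of these torsors for $j\in J$. It is a torsor under $F=\prod_{j\in J}A_{\sigma(j)}$.

The endomorphisms $\delta$ combine to an endomorphism of $X$, which acts on $E_2^{ab}$ in $(*)$ as $2^{a+2b}$. The differential $d_r$ changes $a+2b$ by $2-r$, so $d_r=0$ for $r\ge3$. On the graded piece $E_3^{i-b,b}$ of $H^i(X)$ the endomorphism acts as $2^{i+b}$. Its eigenspace for $2^i$ is therefore a Galois stable direct summand of $H^i(X)$, equal to $E_3^{i,0}$.

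By multiplicativity and \ref{trans}, $E_3^{*,0}$ is the quotient of $H^*(B)$ by the ideal generated by the spaces
$$H^1(A_{\sigma(j)})\cup\tau_j\qquad(j\in J).$$
This ideal is homogeneous for the K\"unneth multigrading. So the part of $E_3^{i,0}$ of multidegree $(1,\ldots,1)$ is again a direct summand. In that multidegree, the ideal is spanned by the tensors $y_1\otimes\cdots\otimes y_i$ with $y_j=\tau_j$ for some $j\in J$. The summand is thus
$$\bigotimes_{k\le n}H^1(A_k)\otimes\bigotimes_{j\in J}\bigl(H^1(E)/\Q_\ell\tau\bigr),$$
and we conclude by \ref{tate}. \qed

\section{Realization of Weil--Deligne representations}

\begin{thm}\label{main} For $i\ge2$ and a Frobenius-semisimple Weil--Deligne representation $V$ over $\Qb$, conditions (a), (b), (c) of Theorem \ref{A} are equivalent.
\end{thm}

\pf Clearly (b) implies (c), and (c) implies (a) by \ref{level}. Assume (a).

{\it Step 1:} Call a representation realizable in degree $i$ if it satisfies (b). This property passes to direct summands and, by taking products of spaces, to direct sums. The product with the Hopf surface $S_2$ shows that realizability in some degree implies realizability in every larger degree. For $L/K$ finite Galois, $V$ is a direct summand of $\Ind_L^K(V|_L)$. So by \ref{weil} we may replace $K$ by a finite extension at any time.

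We may thus assume that inertia acts trivially and that $V$ is indecomposable. Then $V=\chi_\alpha\otimes\Sp(n)$.

{\it Step 2:} Let $w$ be the weight of $\alpha$ and put $m=i-n+1$. Condition (a), applied to the eigenvalues $\alpha$ and $q^{n-1}\alpha$, shows that $\alpha$ and $q^m/\alpha$ are algebraic integers. Set
$$c=\max(0,w-m),\qquad\alpha_0=\alpha/q^c,\qquad w_0=w-2c.$$
Then $\alpha_0$ is an algebraic integer. This is clear if $c=0$. Otherwise $\alpha\overline\alpha=q^w$ gives $\alpha_0=q^m/\overline\alpha$, which is a conjugate of $q^m/\alpha$. As $\alpha_0$ has weight $w_0$, we get $w_0\ge0$. Moreover
\begin{gather}w_0+(n-1)+c\le i,\quad\mbox{with equality if }c>0.\tag{$**$}\end{gather}

{\it Step 3:} If $w_0=0$, then $\alpha_0$ is a root of unity by Kronecker's theorem, and after extending $K$ we have $\alpha_0=1$.

If $w_0>0$, choose $\beta$ with $\beta^{w_0}=\alpha_0$. It is an algebraic integer and a Weil $q$-number of weight $1$. By Honda--Tate theory \cite{Ta} it is a Frobenius eigenvalue of an abelian variety over $\mathbb F_q$. After a finite extension, this abelian variety is a quotient of the Jacobian of a smooth projective curve. Lift the curve to $\mathcal O_K$ and let $A$ be the Jacobian of the generic fibre. For every $\ell$, including $p$, the representation $\WD(H^1(A))$ is unramified and Frobenius-semisimple, has $N=0$, and contains $\chi_\beta$.

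In both cases, since $\Sp(n)=\mathrm{Sym}^{n-1}\Sp(2)$, we see that $V$ is a direct summand of
$$\WD\bigl(H^1(A)^{\otimes w_0}\otimes H^1(E)^{\otimes(n-1)}(-c)\bigr)$$
for every $\ell$; the first factor is omitted if $w_0=0$. By $(**)$ and $i\ge2$ we are not in the case excluded in \ref{torsor}. So $V$ is realizable in degree $w_0+n-1+c$, and hence in degree $i$. \qed

\para Degree $1$ is different. If $X$ has a strictly semistable model, then $\mathrm{Pic}^0(X)$ is the quotient of a Raynaud extension by a discrete lattice \cite{HL}. So $N$ is injective on the part of weight $2$ of $H^1(X)$, and $\Q_\ell(-1)$, which has level $\le1$, is not a direct summand.

\section{Extension by zero as a direct summand}

\para\label{conic} Let $Y$ be smooth and proper over $K$. Let $D=D_1\cup\ldots\cup D_r$ be a strict normal crossings divisor, with complement $j:U\to Y$. Write $D_k$ as the zero scheme of a section $s_k$ of a line bundle $\mathcal L_k$. Fix $m\ge2$.

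In the total space of $\mathcal O\oplus\mathcal L_k\oplus\mathcal O^m\oplus\mathcal O^m$ consider
$$W_k=\{(t,u,v,x):\ tu=s_k,\quad(u,v)\ne0,\quad(tv,x)\ne0\}.$$
The group $\Gm^2$ acts on it by
$$(\lambda,\mu)\cdot(t,u,v,x)=(\lambda t,\ \lambda^{-1}u,\ \lambda^{-1}\mu v,\ \mu x).$$
Put $z=tv$. The quotient of $W_k$ by the first factor is the blowing up of $Y\times(\A^{2m}-0)$, with coordinates $(z,x)$ on $\A^{2m}$, along $\{s_k=0,\ z=0\}$. So $W_k$ is a $\Gm^2$-torsor over the corresponding blowing up of $Y\times\PP^{2m-1}$. By \ref{tate}, the space $X_k=W_k/(\pi^\Z)^2$ is proper over $Y$. Let
$$g:X=X_1\times_Y\cdots\times_YX_r\longrightarrow Y.$$

Near a point of $Y$, those $s_k$ that vanish there form part of a system of coordinates. Replacing each of them by a product $t_ku_k$ preserves smoothness, so $X$ is smooth. For the same reason, $g^{-1}(A)$ has strict normal crossings whenever $A\cup D$ has and $A$ has no component in common with $D$. Finally, the coordinates $t$ and $(z,x)$ identify
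$$g^{-1}(U)=U\times(E\times S_{2m})^r.$$

\begin{pro}\label{shriek} Let $Y'\subset Y$ be open and let $0\le i\le2m-2-3r$. For every $\ell$, the Galois representation $H^i(Y',D\cap Y')(-r)$ is a direct summand of $H^{i+3r}(g^{-1}Y')$.
\end{pro}

\pf Let $\Lambda=\Z/\ell^n$.

{\it Step 1:} We compute $R^bg_*\Lambda$ for $3r\le b\le2m-2$. Let $y$ be a geometric point of $Y$. If $y\notin D_k$, the fibre $W_{k,y}$ is $\Gm\times(\A^{2m}-0)$. If $y\in D_k$, it is the union of the two closed subvarieties
$$\{t=0\}=\{(u,v)\ne0,\ x\ne0\},\qquad\{u=0\}=\{v\ne0,\ (t,x)\ne0\},$$
which meet in $\{v\ne0,\ x\ne0\}$. These three varieties are connected and have no cohomology in degrees $1,\ldots,2m-2$. By Mayer--Vietoris the same holds for $W_{k,y}$.

Let $e$ be the number of indices $k$ with $y\notin D_k$. In degrees $\le2m-2$, the product $\prod_kW_{k,y}$ then has the cohomology of $\Gm^e$. The fibre $X_y$ is its quotient by $\Z^{2r}$. By \ref{facts}(i) and the Hochschild--Serre spectral sequence,
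$$H^b(X_y,\Lambda)=0\qquad\mbox{for }2r+e<b\le2m-2.$$
By \ref{facts}(ii), $R^bg_*\Lambda=0$ for $3r<b\le2m-2$, and $R^{3r}g_*\Lambda$ vanishes along $D$.

{\it Step 2:} Let $\eta\in H^{3r}_{et}((E\times S_{2m})^r,\Lambda(r))$ be the product, over the $r$ factors, of the class of the origin of $E$ with $\tau'$. It is defined over $K$, and it generates the geometric cohomology in that degree. It gives a map $\Lambda(-r)[-3r]\to j^*Rg_*\Lambda$ on $U$. By adjunction and truncation we get maps
$$j_!\Lambda(-r)[-3r]\longrightarrow\tau_{\le3r}Rg_*\Lambda\longrightarrow R^{3r}g_*\Lambda[-3r].$$
The composite is an isomorphism, as one checks on stalks using step 1. So $j_!\Lambda(-r)[-3r]$ is a direct summand of
$$\tau_{\le3r}Rg_*\Lambda=\tau_{\le2m-2}Rg_*\Lambda.$$
This complex computes the cohomology of $g^{-1}Y'$ in degrees $\le2m-2$. All maps are defined over $K$ and are compatible as $n$ varies, so we may pass to the limit. \qed

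\begin{thm}\label{mixed} Let $Z$ be a quasi-projective $K$-scheme and $Z'\subset Z$ a closed subscheme. There are a smooth proper $X$ over $K$ and integers $a,b$ such that $H^i(Z,Z')(-a)$ is a direct summand of $H^{i+b}(X)$ for all $i$ and $\ell$.
\end{thm}

\pf {\it Step 1:} By Jouanolou's device there is an affine scheme which is a torsor under a vector bundle over $Z$. Pulling back to it, we may assume that $Z$ is closed in $\A^n$. Let
$$T=(Z\times\{0\})\cup(Z'\times\A^1)\cup(\A^n\times\{1\})\subset\A^{n+1}.$$
Excision and homotopy invariance give
$$H^i(Z,Z')=H^i(T,\A^n\times\{1\})=H^{i+1}(\A^{n+1},T).$$
Choose a smooth projective $Y\to\PP^{n+1}$ which is an isomorphism over $\A^{n+1}-T$, and such that the complement of this open set in $Y$ is a strict normal crossings divisor. Write the divisor as $A\cup D$, where $A$ is the preimage of the hyperplane at infinity and $D$ is the union of the other components. By proper base change,
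$$H^i(Z,Z')=H^{i+1}(Y-A,\,D-A).$$

{\it Step 2:} Apply \ref{shriek} to $(Y,D)$ and $Y'=Y-A$, with $m$ large. We get a smooth proper $X'$ with a strict normal crossings divisor $A'$, such that $H^*(Z,Z')$ is a direct summand of $H^*(X'-A')$ up to a fixed shift and twist.

Apply \ref{shriek} again, now to $(X',A')$ and the open subset $X'$ itself. We get a smooth proper $X$ such that $H^*(X',A')$ is a direct summand of $H^*(X)$ up to a fixed shift and twist. Taking duals with \ref{facts}(iii), the same holds for $H^*(X'-A')$, and hence for $H^*(Z,Z')$. \qed

\section{A harmonic function on the tree}

\para\label{gamma} Let $B$ be a definite quaternion algebra over $\Q$ which is split at $p$. Fix an identification $B\otimes\Q_p=M_2(\Q_p)$ and a maximal $\Z[1/p]$-order $R$ in $B$. Let $\Gamma$ be a sufficiently small congruence subgroup of the group of elements of $R$ of reduced norm $1$. It is a discrete, cocompact, torsion free subgroup of $\mathrm{SL}_2(\Q_p)$. It acts freely and without inversions on the Bruhat--Tits tree $\mathfrak T$. Let $M=\Q_p^2$ be its standard representation.

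A function $f$ on the vertices of $\mathfrak T$ is {\it harmonic} if $\sum_{w\sim v}f(w)=(p+1)f(v)$ for all $v$. If $f$ is equivariant and takes values in a unitary representation of $\Gamma$, it must be constant. We construct a non-unitary twist of $M$ for which this fails. The point is that the twist is defined over $\Z$, so that it can act on a power of an elliptic curve. The use of lattices in coefficient systems on the tree is in the spirit of \cite{Vi}.

\begin{pro}\label{harm} There is a $\Z[\Gamma]$-module $\mathcal H$, free of rank $4(p+1)$ over $\Z$, and a nonzero $\Gamma$-equivariant harmonic function on $\mathfrak T$ with values in $\mathbf F=M\otimes_\Z\mathcal H$.
\end{pro}

\pf Represent each vertex $v$ by the lattice $L_v\subset\Q_p^2$ whose generalized index in $\Z_p^2$ is $1$ or $p$. Call $v$ even or odd accordingly. Put
$$R_v=\{x\in R:\ x\Z_p^2\subset L_v\}.$$
This is a free $\Z$-module of rank $4$, and $\gamma R_v=R_{\gamma v}$ for $\gamma\in\Gamma$. Let $R_v'=pR_v$ for even $v$ and $R_v'=R_v$ for odd $v$. For any two distinct neighbours $w_1,w_2$ of $v$, the lattice $L_{w_1}\cap L_{w_2}$ is $pL_v$ or $L_v$ respectively. Hence
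\begin{gather}R_{w_1}\cap R_{w_2}=R_v'.\tag{$\dagger$}\end{gather}
Define
$$\mathcal H_v=\Bigl(R_v\oplus\bigoplus_{w\sim v}R_w\Bigr)\Big/\bigl\{(-(p+1)y,\ (y)_{w\sim v}):\ y\in R_v'\bigr\}.$$
For a neighbour $w$ of $v$, the map $R_v\oplus R_w\to\mathcal H_v$ is injective. Its cokernel is the quotient of $\bigoplus_{w'\ne w}R_{w'}$ by the diagonal copy of $R'_v$, where $w'$ runs through the other neighbours of $v$. There are $p\ge2$ of them, so this cokernel is torsion free by $(\dagger)$. Thus $\mathcal H_v$ is free of rank $4(p+1)$ and contains $R_v\oplus R_w$ as a direct summand.

For each edge $\{v,w\}$ we can therefore choose an isomorphism $\mathcal H_v\cong\mathcal H_w$ which is the identity on $R_v\oplus R_w$. As $\Gamma$ acts freely on the edges, we can make these choices equivariantly. Since $\mathfrak T$ is a tree, they identify all $\mathcal H_v$ with one $\Z[\Gamma]$-module $\mathcal H$.

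Let $f(v)\in\Hom_\Q(B,\mathcal H\otimes\Q)$ be the linear extension of $R_v\to\mathcal H_v=\mathcal H$. The function $f$ is nonzero and equivariant. For a neighbour $w$ of $v$, the map $R_w\to\mathcal H_v$ is the restriction of $f(w)$. So the relation defining $\mathcal H_v$ says that $f$ is harmonic at $v$. Finally, $B\otimes\Q_p\cong M^2$ and $M$ is self-dual, so
$$\Hom_\Q(B,\mathcal H\otimes\Q)\otimes\Q_p\cong\mathbf F^2.$$
One of the two components of $f$ is nonzero. \qed

\section{An irreducible representation which is not pure}

\para\label{derham} From now on $\ell=p$. Let $\Omega$ be Drinfel'd's half plane over $\Q_p$ and let $X_\Gamma=\Gamma\backslash\Omega$. Let $\mathbf F$ be as in \ref{harm}, and let $H$ be the first de Rham cohomology of $X_\Gamma$ with coefficients in the local system defined by $\mathbf F$. It carries operators $\phi_0$ and $N$ as in \cite{GK}. We recall their description from \cite{CI} and \cite{IS}, section 4.

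Let $C^0(\mathbf F)$ and $C^1(\mathbf F)$ be the cochains on $\mathfrak T$, and let $C_{har}(\mathbf F)\subset C^1(\mathbf F)$ be the harmonic ones. There is an exact sequence
$$0\longrightarrow H^1(\Gamma,\mathbf F)\longrightarrow H\longrightarrow C_{har}(\mathbf F)^\Gamma\longrightarrow0.$$
The operator $\phi_0$ acts as $1$ on the left term and as $p$ on the right term. This gives a splitting $H=H'\oplus H''$. Up to sign, $N:H''\to H'$ is the natural map
$$C_{har}(\mathbf F)^\Gamma\longrightarrow C^1(\mathbf F)^\Gamma/dC^0(\mathbf F)^\Gamma=H^1(\Gamma,\mathbf F).$$

We filter $M\otimes\mathcal O_\Omega$ by taking the tautological line bundle as $\Fil^1$, and give $H$ the resulting Hodge filtration. The Kodaira--Spencer map of this line bundle is an isomorphism. So the first graded piece of the de Rham complex is acyclic, and
$$H=\Fil^0H\supset\Fil^1H=\Fil^2H\supset\Fil^3H=0.$$

\begin{lem}\label{kernel} We have $\dim H'=\dim H''$, and $N:H''\to H'$ is not injective.
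\end{lem}

\pf The representation $M$ of $\Gamma$ is irreducible and unbounded, whereas $\mathcal H\otimes\Q_p$ and its dual are bounded. Hence $\mathbf F$ has neither invariants nor coinvariants. So if $X_\Gamma$ has genus $g$, both $H'=H^1(\Gamma,\mathbf F)$ and $H''\cong H_1(\Gamma,\mathbf F)$ have dimension $(g-1)\dim\mathbf F$.

The function $f$ of \ref{harm} is not constant, because $\mathbf F^\Gamma=0$. Thus $df$ is a nonzero element of $C_{har}(\mathbf F)^\Gamma$, and it is killed by $N$. \qed

\para\label{compare} By the theorem of Cherednik and Drinfel'd \cite{BC}, over a finite unramified extension $K$ of $\Q_p$ the curve $X_\Gamma$ is a connected component of a Shimura curve. Let $\mathcal A\to X_{\Gamma,K}$ be the universal abelian surface, and let $\mathbb V$ be its relative $H^1$ with coefficients in $\Q_p$. Let $D_0=\Q_p^2$, with Frobenius $\bigl(\begin{smallmatrix}0&p\\1&0\end{smallmatrix}\bigr)$, trivial filtration and $N=0$.

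Over $\widehat{\Q_p^{ur}}$, the filtered $F$-isocrystal associated with $\mathbb V$ is the descent of $(M\otimes\mathcal O_\Omega)\otimes D_0$ (\cite{IS}, section 5). The local system $\mathcal H\otimes\Q_p$ extends to the formal model of $X_\Gamma$, and is associated with the unit root isocrystal defined by $\mathcal H$. Put
$$V=H^1_{et}(X_{\Gamma,C},\mathbb V\otimes\mathcal H).$$
The comparison theorem with coefficients for semistable curves (\cite{Fa}; see \cite{CI} and \cite{IS}, section 3) now says the following. As a representation of the inertia group $I$, the space $V$ is semistable, and its filtered $(\phi,N)$-module is
$$H\otimes D_0\otimes\widehat{\Q_p^{ur}}.$$
In particular $H\otimes D_0$ is weakly admissible over $\Q_p$. By \cite{CF} it corresponds to a semistable representation $V_0$ of the Galois group of $\Q_p$, and $V_0\cong V$ as representations of $I$.

\begin{thm}\label{impure} There is a smooth, proper, geometrically connected rigid space $X$ over $\Q_p$ such that $H^3(X)\otimes\Qb_p$ contains an irreducible two dimensional crystalline representation whose filtration has jumps $0$ and $2$ and whose Frobenius eigenvalues are of the form $\lambda$, $p\lambda$.
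\end{thm}

\pf {\it Step 1:} Over $\Qb_p$ the module $D_0$ splits into two lines, with Frobenius $\pm\sqrt p$. Hence $H\otimes\Qb_p$, with Frobenius $\sqrt p\,\phi_0$, is weakly admissible. We keep the notation $H=H'\oplus H''$ for it. The slopes of $H'$ and $H''$ are $1/2$ and $3/2$.

Every line in $H'$ is a subobject with Newton number $1/2<2$. Therefore $\Fil^2H\cap H'=0$. By \ref{kernel}, the equality of the Hodge and Newton numbers of $H$ reads
$$2\dim\Fil^2H=\tfrac12\dim H'+\tfrac32\dim H''=2\dim H''.$$
So $\Fil^2H$ is the graph of a linear map $\mathcal L:H''\to H'$.

By \ref{kernel} there is a nonzero $x\in H''$ with $Nx=0$. The line through $x$ is a subobject with Newton number $3/2<2$, so $x\notin\Fil^2H$. This means that $\mathcal Lx\ne0$. The plane spanned by $x$ and $\mathcal Lx$ is stable under Frobenius and killed by $N$. It meets $\Fil^2H$ in a line, so its Hodge and Newton numbers both equal $2$. It thus corresponds to a two dimensional crystalline subrepresentation $W$ of $V_0\otimes\Qb_p$, with Frobenius eigenvalues $\sqrt p$ and $p\sqrt p$. Since neither slope is $0$ or $2$, the representation $W$ is irreducible.

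{\it Step 2:} Let $E_0$ be an elliptic curve over $\Q_p$ with good ordinary reduction, so that $H^1(E_0)$ contains an unramified line. The group $\Gamma$ acts on the abelian variety $\Hom_\Z(\mathcal H,E_0)\cong E_0^{4(p+1)}$. Over $K$ put
$$\mathcal E=\Gamma\backslash\bigl(\Omega\times\Hom_\Z(\mathcal H,E_0)\bigr),\qquad X'=\mathcal A\times_{X_\Gamma}\mathcal E.$$
The space $X'$ is smooth, proper and geometrically connected. Its relative cohomology over $X_\Gamma$ is the exterior algebra on $\mathbb V\oplus(\mathcal H\otimes H^1(E_0))$.

Consider the endomorphism of $X'$ given by multiplication by $2$ on $\mathcal A$ and by $3$ on $\mathcal E$. It acts as $2^a3^b$ on the part of bidegree $(a,b)$ of this algebra, and so it splits the Leray spectral sequence. Its eigenspace for $6$ in $H^3(X')$ is $V\otimes H^1(E_0)$. Hence $W$ embeds $I$-equivariantly into $H^3(X')\otimes\Qb_p$.

{\it Step 3:} Let $X$ be the space over $\Q_p$ that \ref{weil} attaches to $X'$. Since $K/\Q_p$ is unramified,
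$$\Hom_I\bigl(W,\,H^3(X)\otimes\Qb_p\bigr)\ne0.$$
This space is an unramified representation of the Galois group of $\Q_p$, so it contains a character $\chi$. The irreducible representation $W\otimes\chi$ then embeds into $H^3(X)\otimes\Qb_p$, and it has the required properties. \qed

\end{document}
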